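\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
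\DeclareMathOperator{\CKE}{CKE}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Val}{Val}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title[Moduli of coupled K\"ahler-Einstein manifolds]{Projective moduli spaces of\\ coupled K\"ahler-Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct the moduli space of Fano manifolds carrying a coupled K\"ahler-Einstein (CKE) metric for a rational decomposition of the anticanonical bundle, with no assumption on automorphisms. It is a Zariski open subset of a projective good moduli space, whose points are polystable multigraded cones and on which the coupled CM line bundle is ample. The main tool is quantization: the degenerations which compute the stability threshold at level $k$ lie in a bounded family independent of $k$. Properness then follows by an algebraic continuity method, without any finite generation theorem for valuations of higher rank.
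\end{abstract}
\maketitle
\tableofcontents

%==============Section 1==========================
\section{Introduction}
Let $X$ be an $n$-dimensional Fano manifold. A {\it rational decomposition} is an $N$-tuple $(L_{[i]})$ of ample $\Q$-line bundles with $\sum_i L_{[i]}=-K_X$. Following Hultgren-Witt Nystr\"om \cite{HN19}, K\"ahler forms $\omega_{[i]}\in 2\pi c_1(L_{[i]})$ make up a {\it coupled K\"ahler-Einstein} (CKE) metric if
\[
\Ric(\omega_{[1]})=\cdots=\Ric(\omega_{[N]})=\sum_{i=1}^N\omega_{[i]}.
\]
For $N=1$ this is the K\"ahler-Einstein equation, which is tied to algebraic geometry by two theorems: solvability is a stability condition, and the solutions are parametrized by an open subset of a projective moduli space. The coupled version of the first theorem is due to Fujita-Hashimoto \cite{FH24}, after work of Zhang \cite{Zha24}. This paper proves the coupled version of the second. The prospect of such a moduli space was pointed out by Takahashi \cite{Tak21}, on the basis of the moment map picture of Datar-Pingali \cite{DP20}, as a motivation for the study of CKE metrics.

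The first problem is to say what a limit of decompositions should be. When $X$ degenerates to a singular Fano variety, the $L_{[i]}$ need not extend as $\Q$-line bundles. This happens already when $\P^1\times\P^1$ degenerates to a quadric cone. Moreover, different $(X,L_{[i]})$ must be allowed to degenerate to different varieties \cite{Has23}. We therefore degenerate a ring. Choose $r$ such that all $rL_{[i]}$ are line bundles, and set
\begin{equation}\label{lattice}
\kappa:=(1,\ldots,1),\qquad \Lambda:=r\Z^N+\Z\kappa,\qquad \Lambda^+:=\Lambda\cap\R_{\geq0}^N,
\end{equation}
\begin{equation}\label{ring}
R:=\bigoplus_{m\in\Lambda^+}H^0(X,L_m),\qquad L_m:=\sum_i m_iL_{[i]}.
\end{equation}
With this lattice, $\Spec R$ is Gorenstein and klt, and $\omega_R\simeq R(-\kappa)$. We call any graded algebra with these properties a {\it coupled Fano cone}. The valuative form of coupled stability makes sense for such cones (Definition \ref{stability}).

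\subsection{Main results}
Fix $n,N,r$ and the Hilbert function $h(m)=\dim R_m$.
\begin{thm}\label{main}
The semistable coupled Fano cones with Hilbert function $h$ form an algebraic stack $\cM$ of finite type over $\C$ with affine diagonal. Moreover:
\begin{enumerate}
\item $\cM$ has a good moduli space $M$, whose closed points are the isomorphism classes of polystable cones.
\item $M$ is proper.
\item The coupled CM line bundle descends to an ample $\Q$-line bundle on $M$. In particular, $M$ is a projective scheme.
\item The construction \eqref{ring} identifies the isomorphism classes of decomposed Fano manifolds $(X,(L_{[i]}))$ with the given invariants which admit a CKE metric with the closed points of a Zariski open subset $M^{\CKE}\subset M$.
\end{enumerate}
\end{thm}
Thus CKE manifolds have a quasi-projective moduli space, and a family of them over a punctured curve has a unique polystable limit after a finite base change. Here are two consequences which do not mention cones.
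\begin{cor}\label{families}
Let $\cX\to B$ be a smooth family of Fano manifolds over a variety, and let $\cL_{[i]}$ be relatively ample $\Q$-line bundles with $\sum_i\cL_{[i]}=-K_{\cX/B}$.
\begin{enumerate}
\item The fibers which have finite automorphism group and admit a CKE metric form a Zariski open subset of $B$.
\item If $B$ is a smooth projective curve and all fibers admit CKE metrics, then $\sum_i (\cL_{[i]}^{n+1})/(L_{[i]}^n)\leq0$. Equality holds if and only if all the decomposed fibers are isomorphic.
\end{enumerate}
\end{cor}
All four parts of Theorem \ref{main} depend on the following result, which reduces stability to a problem of finite dimensional invariant theory.
\begin{thm}\label{introbdd}
For every $p$ there is $p'$ with the following property. If a coupled Fano cone with Hilbert function $h$ is generated in degrees at most $p$ and is not semistable, then it has a destabilizing degeneration to a coupled Fano cone generated in degrees at most $p'$.
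\end{thm}
The proof uses quantization. At each level $k$ the stability threshold is a log canonical threshold, so it is computed by a divisor. The associated degeneration is controlled only up to level $k$. We show by an elementary Jacobian argument that control at one large level gives control at all levels, with constants independent of $k$.

\subsection{Relation to other results}
For $N=1$, Theorem \ref{main} is a form of the K-moduli theorem, established in \cite{Jia20, BX19, ABHX20, BLX22, CP21, XZ20, BHLX21, LXZ22} among others; see the book \cite{Xu25}. The proofs of properness in \cite{BHLX21, LXZ22} and \cite{BLXZ25} rely on finite generation for valuations of higher rank. Our proof does not, and it appears to be new even for $N=1$. There is also a moduli theory for weighted K-stability with a continuous positive weight on the moment polytope; see \cite{Aps26} and the work of Blum-Liu-Xu-Zhuang announced there. Coupled stability corresponds to Dirac masses at the vertices of the polytope, and is outside that theory.

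For $N\geq2$, local deformations of CKE manifolds were studied by Nakamura \cite{Nak20}. We know of no earlier global moduli space, even with finite automorphism groups. The quantization of CKE metrics is due to \cite{Tak21}. The thresholds that we use are variants of those of \cite{FO18, BJ20}, whose coupled versions were related to balanced metrics in \cite{RTZ21, Has23}.

Several ideas come from the case $N=1$. That an optimal degeneration preserves the threshold is the principle of \cite{BLZ22}, and Proposition \ref{finitelevel} is close in spirit to \cite[Proposition 7.13]{Bir19}. Section \ref{secgms} follows the strategy of \cite{LWX21, BX19, ABHX20}. Section \ref{secproper} is an algebraic version of the conical continuity method used in \cite{LWX19, ADL24}. The use of Harder-Narasimhan filtrations and of twisted families in Section \ref{secproj} is taken from \cite{CP21, XZ20}. Analysis enters only through \cite{HN19, FH24}.

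\subsection{Organization of the paper}
Section \ref{secpre} introduces cones, stability and the CM line bundle. In Section \ref{secquant} we prove Theorem \ref{introbdd}. The good moduli space is constructed in Section \ref{secgms}, and its closed points are compared with CKE metrics in Section \ref{secpoly}. Sections \ref{secproper} and \ref{secproj} prove properness and projectivity.

\subsection{Conventions and remarks}
As in \cite{Tak21}, $[i]$ marks the $i$-th component and $(k)$ the level. The level $k$ is always sufficiently divisible. We work over $\C$. The other algebraically closed fields which occur are abstractly isomorphic to $\C$, so our results apply to them with the same constants. We use \cite{Kol13} for adjunction, inversion of adjunction and lc centers. Resolutions are equivariant for the torus at hand.

Only rational decompositions are considered. We do not construct metrics at the points of $M\setminus M^{\CKE}$, and we do not claim that $M^{\CKE}$ meets every component of $M$.

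%==============Section 2==========================
\section{Preliminaries}\label{secpre}
\subsection{Coupled Fano cones}
Keep the notation \eqref{lattice}. Let $e_1,\ldots,e_N$ be the standard basis of $\Z^N$, and call a weight {\it pure} if it is a multiple of some $e_i$. The {\it degree} $|\cdot|\colon\Lambda\to\Z$ is the surjective homomorphism which is a positive multiple of $\sum_im_i$. Put
\[
d:=n+N,\qquad a:=|\kappa|,\qquad \T:=\Hom(\Lambda,\C^*).
\]
We fix any function $h\colon\Lambda^+\to\N$ such that $h(0)=1$, $h(m)=O(|m|^n)$, the support of $h$ generates $\Lambda$, and each $k^{-n}h(ke_i)$ has a positive limit as $k\to\infty$ in $r\N$. All constants may depend on $h$.
\begin{dfn}
A coupled Fano cone, or simply a cone, is $Z=\Spec R$, where $R$ is a finitely generated $\Lambda^+$-graded domain with Hilbert function $h$, such that $Z$ is Gorenstein and klt and $\omega_Z$ has a generator $\Omega$ of weight $\kappa$. A marking is a line $\C f\subset R_{q\kappa}$, for some integer $q>0$.
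\end{dfn}
The subring $\bigoplus_k R_{ke_i}$ has dimension $n+1$, and $\dim Z=d$. We write $R_{(j)}$ for the part of degree $j$. By a {\it torus of $Z$} we mean a torus $T\supset\T$ of graded automorphisms. It is a torus of $(Z,f)$ if $f$ is an eigenvector. The $T$-weight of $\Omega$ is denoted by $\kappa_T$.

A {\it family} over a scheme $B$ is a finitely presented flat graded $\cO_B$-algebra $\cR$ whose geometric fibers are cones. A marking of it is a line subbundle $\cN\subset\cR_{q\kappa}$. The stack $\cF$ of families is the increasing union of the open substacks $\cF_p$ of algebras generated in degrees at most $p$.

A choice of bases of the $R_m$ with $0<|m|\leq p$ turns an object of $\cF_p$ into a point of a multigraded Hilbert scheme, which is a closed subscheme of a finite product of Grassmannians \cite{HS04}. These points form an open subscheme $U_p$. Indeed, Gorenstein klt is the same as Gorenstein rational, which is an open condition in flat families \cite{Elk78} and can be tested at the vertex; and the weight of $\Omega$ is locally constant. Hence
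\[
\cF_p=[U_p/G_p],\qquad G_p:=\prod_{0<|m|\leq p}\GL(h(m)).
\]
For fixed $q$, marked cones are described in the same way by the projective bundle of lines in $\cR_{q\kappa}$.

\begin{lem}\label{smooth}
The ring \eqref{ring} is a cone, and it determines $(X,(L_{[i]}))$. The cones obtained in this way form an open substack of $\cF$.
\end{lem}
\begin{proof}
The points of $\Lambda$ with positive coordinates are those of $\kappa+\Lambda^+$. So $Y:=\Spec_X\bigoplus_{m\in\Lambda^+}L_m$ is locally the product of $X$ with a Gorenstein toric variety, and $\omega_Y$ is the pull-back of $\omega_X\otimes L_\kappa=\cO_X$, placed in weight $\kappa$. Since the $L_{[i]}$ are ample, $R$ is finitely generated and $Y\to Z$ is proper and birational. This map is crepant, so $Z$ is a cone. We recover $X$ as $\Proj\bigoplus_jR_{j\kappa}$. The $\kappa$-semistable locus of $Z$ is the $\T$-torsor $\Spec_X\bigoplus_{m\in\Lambda}L_m$, which gives back the $L_m$.

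Suppose that $Z$ is a fiber of a family $\cR$. Then $\cX:=\Proj\bigoplus_j\cR_{j\kappa}$ is flat and proper, so it is a smooth Fano family nearby. The semistable points with non-trivial stabilizer have closed image in $\cX$. After shrinking the base, the semistable locus is therefore a torsor, and it defines line bundles $\cL_m$. On nearby fibers $\cL_{re_i}$ is ample and $\cL_\kappa$ is anticanonical. There the injections $R_m\to H^0(L_m)$ are bijective, because $h^0(L_m)=\chi(L_m)=h(m)$ by Kodaira vanishing.
\end{proof}

The log canonical threshold of a product of powers of homogeneous ideals is attained at the vertex. It is therefore lower semicontinuous and constructible in families. When a torus acts on a projective family of such ideals on $Z$, the minimum is attained at a fixed point, by Borel's theorem.

\subsection{Valuations and stability}
For a rational top form $\theta$ and a real valuation $v$ on a function field, put $A_\theta(v):=A_Y(v)+v(\dv_Y\theta)$, where $Y$ is any smooth proper model and $A_Y$ is its log discrepancy function \cite{JM12}. Suppose that a torus $T$ acts and that $v$ is invariant. For a real cocharacter $\xi$, the {\it twist} $v_\xi$ is the invariant valuation with $v_\xi(g)=v(g)+\langle\alpha,\xi\rangle$ for $g$ of weight $\alpha$. If $\theta$ has weight $\alpha$, then
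\begin{equation}\label{twist}
A_\theta(v_\xi)=A_\theta(v)+\langle\alpha,\xi\rangle.
\end{equation}
This is checked on a birational model $Q\times T$, where $\theta$ is a character times an invariant form (cf.\ \cite[Section 6.1]{Xu25}).

On a cone we put $A:=A_\Omega$, and let $\Val$ be the set of $\T$-invariant valuations with $A<\infty$. We write $v\geq0$ if $v$ is non-negative on $R$, in which case $A(v)$ is the usual log discrepancy. This can always be arranged by a $\T$-twist. By Izumi's inequality, or by Lemma \ref{izumi} below,
\[
\|v\|:=\sup\big\{|v(g)|/|m| \ \big|\ m\neq0,\ 0\neq g\in R_m\big\}
\]
is finite for $v\in\Val$. Let $\nu_{[i]}^{(k)}(v)$ be the uniform probability measure on the jumping numbers of $v$ on $R_{ke_i}$, divided by $k$. These measures have a weak limit $\nu_{[i]}(v)$ \cite{BC11}. Denote the barycenters by $S^{(k)}_{[i]}(v)$ and $S_{[i]}(v)$, and their sums over $i$ by $S^{(k)}(v)$ and $S(v)$. By \cite[Corollary 2.10]{BJ20}, applied to the section rings $\bigoplus_kR_{ke_i}$, there is a sequence $\e_k\to0$ depending only on $Z$ such that
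\begin{equation}\label{BJ}
S^{(k)}(v)\leq(1+\e_k)S(v)\quad\text{for all }v\geq0.
\end{equation}
For a marked cone and a rational number $t\in(0,1]$ we set
\[
\beta_t(v):=A(v)-tS(v)-(1-t)\frac{v(f)}{q},\qquad \beta:=\beta_1=A-S.
\]
The marking is an auxiliary device and plays no role when $t=1$. We call an integer valued $v\in\Val$ {\it special} if $Z_v:=\Spec\gr_vR$ is a cone. We mark $Z_v$ by the initial term of $f$.
\begin{dfn}\label{stability}
A cone is semistable if $\beta\geq0$ on $\Val$. It is polystable if moreover $Z_v\simeq Z$ for every special $v$ with $\beta(v)=0$. A marked cone is $t$-semistable if $\beta_t\geq0$ on $\Val$.
\end{dfn}
By \eqref{twist}, $\beta_t$ is invariant under $\T$-twists. For a torus $T$ of $Z$ and $T$-invariant $v$ we have $\beta(v_\xi)=\beta(v)+\Fut(\xi)$, where $\Fut$ is linear and independent of $v$. On a semistable cone $\Fut$ vanishes.

We also recall Demazure's description of graded rings (\cite{Wat81}, \cite[Section 9.3]{Kol13}). On $W:=\Proj\bigoplus_jR_{(j)}$ there are an ample $\T$-invariant $\Q$-divisor $L$ and an effective branch divisor $\Delta$ with $R_{(j)}=H^0(W,\lfloor jL\rfloor)$ and $K_W+\Delta\sim_\Q-aL$. A valuation $u$ on $W$ and $s\in\R$ define a valuation $v$ on $Z$, with
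\begin{equation}\label{coneformula}
v(g)=u(g)+sj\quad(g\in R_{(j)}),\qquad A(v)=A_{W,\Delta}(u)+as.
\end{equation}
Every valuation compatible with the degree grading is of this form, and $v\geq0$ if and only if $s\geq0$. In particular $(W,\Delta)$ is klt. The same description holds over a smooth curve.

\subsection{Degenerations and the coupled CM line bundle}
Let $\cK$ be the weight $\kappa$ part of the relative canonical module, a line bundle on $\cF$. On $\cF_p$, the bundle $\det\cR_{ke_i}$ is a polynomial in $k$ of degree at most $n+1$ whose coefficients are $\Q$-line bundles \cite{KM76}. Its leading coefficient defines
\[
\cS_{[i]}:=\lim_{k\to\infty}\frac{\det\cR_{ke_i}}{k\,h(ke_i)},\qquad
\lambda_t:=\cK-t\sum_i\cS_{[i]}-\frac{1-t}{q}\,\cN.
\]
The {\it coupled CM line bundle} is $\lambda:=\lambda_1$.

The $\C^*$-equivariant families of cones over $\A^1$ with general fiber $Z$ are the Rees algebras
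\[
\cZ_v:=\Spec\bigoplus_{j\in\Z}z^{-j}\{g\in R\mid v(g)\geq j\}
\]
of special valuations, where $z$ has weight $-1$. The order of vanishing along $\{z=0\}$ is the Gauss extension of $v$ with value $1$ on $z$, so $v$ is divisorial or trivial (cf.\ \cite[Section 4]{BHJ17}). The log discrepancy of $\Omega\wedge dz$ at this extension is $A(v)+1$. Hence
\begin{equation}\label{generator}
z^{-A(v)}\,\Omega\wedge dz\quad\text{generates }\omega_{\cZ_v}.
\end{equation}
It follows that {\it the weight of $\lambda_t$ at the central fiber is $\beta_t(v)$}.

Let $U$ be $U_p$ or its marked version. For $\bx\in U$ and a cocharacter $\zeta$ of the diagonal torus of $G_p$, let $\bx_\zeta$ be the limit in the ambient projective scheme. If $\bx_\zeta\in U$, we obtain a special valuation, and we write $\beta_t(\bx,\zeta)$ for its invariant. Conversely, every special $v$ with $Z_v\in\cF_p$ arises in this way from bases compatible with $v$. If $v$ is invariant under a torus $T$, the bases can be chosen so that $T$ is diagonal too.

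\begin{lem}\label{fan}
There is a finite set $\Xi$ of diagonal cocharacters with the following property. If $\bx_\zeta\in U$, then $\zeta=\sum c_\rho\rho$ with $c_\rho>0$, where each $\rho$ in the sum belongs to $\Xi$, fixes $\bx_\zeta$ and satisfies $\bx_\rho\in U$. Moreover
\[
\beta_t(\bx,\zeta)=\sum c_\rho\,\beta_t(\bx,\rho).
\]
The weights of $\cK$, $\cS_{[i]}$ and $\cN$ under $\rho\in\Xi$ at $\rho$-fixed points of $U$ take finitely many values.
\end{lem}
\begin{proof}
Embed the ambient scheme equivariantly in the projective space of a representation. Take a complete rational fan of cocharacters on whose cones the differences of the weights of the representation do not change sign. Let $\Xi$ consist of the generators of its rays, and write $\zeta$ in terms of the smallest cone containing it. A weight of $\bx$ which is minimal for $\zeta$ is minimal for each of the $\rho$. So $\rho$ fixes $\bx_\zeta$ and $(\bx_\rho)_\zeta=\bx_\zeta$. As $U$ is open and invariant, $\bx_\rho\in U$. Finally, the $\rho$-weight of a line bundle is locally constant on $U^\rho$, and $\bx_\rho$, $\bx_\zeta$ lie in the same component of $U^\rho$.
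\end{proof}

We need finite generation only in the following form \cite[Corollaries 1.3.2 and 1.4.3]{BCHM10}.
\begin{thm}\label{BCHM}
If $E$ is a prime divisor of log discrepancy at most $1$ over an affine klt pair, then the Rees algebra of the valuation ideals of $\operatorname{ord}_E$ is finitely generated.
\end{thm}

%==============Section 3==========================
\section{Quantization and boundedness}\label{secquant}
\subsection{The quantized threshold}
A {\it basis divisor} at level $k$ is
\[
D=\frac{1-t}{q}\dv(f)+t\sum_{i=1}^N\frac{1}{k\,h(ke_i)}\sum_j\dv(g_{[i],j}),
\]
where $(g_{[i],j})_j$ is a basis of $R_{ke_i}$. The maximum of $v(D)$ over all bases is $tS^{(k)}(v)+(1-t)v(f)/q$, and it is attained by the bases compatible with $v$. Set
\[
\delta^{(k)}:=\inf_D\lct(Z;D).
\]
\begin{lem}\label{threshold}
The following properties hold:
\begin{enumerate}
\item For every torus $T$ of $(Z,f)$, the infimum is attained by $T$-eigenbases.
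\item $\delta^{(k)}$ is lower semicontinuous in families, and is invariant under extensions of algebraically closed fields.
\item If $(Z,f)$ is $t$-semistable, then $\delta^{(k)}\geq(1+\e_k)^{-1}$. Otherwise $\limsup_k\delta^{(k)}<1$.
\end{enumerate}
\end{lem}
\begin{proof}
To complete flags $F_{[i]}^\bullet$ in the $R_{ke_i}$ attach the formal product of ideals
\[
\fa(F):=(f)^{(1-t)/q}\prod_{i,j}(F_{[i]}^j)^{t/(kh(ke_i))}.
\]
If $D$ comes from bases adapted to $F$, then $v(D)\geq v(\fa(F))$ for all $v$. Conversely, given $D$ and $v$, ordering the bases by decreasing value of $v$ gives flags for which equality holds. So $\delta^{(k)}$ is the minimum of $\lct(\fa(F))$ on a product of flag varieties. This proves (2), and Borel's theorem gives (1). Item (3) follows from \eqref{BJ} and $S^{(k)}(v)\to S(v)$.
\end{proof}

\begin{lem}\label{degenerate}
Let $T$ be a torus of $Z$, and let $D$ be a positive rational combination of divisors of $T$-eigenfunctions such that $(Z,D)$ is lc but not klt. Then there is a non-trivial $T$-invariant special valuation $v\geq0$ with $A(v)=v(D)$.

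If $D'$ is a positive rational combination of divisors of elements of $R$ such that $(Z,D')$ is lc and $A(v)=v(D')$, then $(Z_v,D'_0)$ is lc, where $D_0'$ is defined by the initial terms.
\end{lem}
\begin{proof}
Let $Y\to Z$ be a log resolution of $D$, and let $E_j$ be the components of the total transform of $D$ and the exceptional divisors. Choose $G=\sum\gamma_jE_j$ with rational $\gamma_j>0$ such that $-G$ is relatively ample and the numbers $A(E_j)/\gamma_j$ are distinct. Among the lc places $E_j$, let $E$ be the one with the smallest such number $s$. For large divisible $l$, a general $g\in H^0(Y,-lG)\subset R$ has divisor $lG+H$, with $H$ smooth and transversal to $\sum E_j$. For small $\e>0$ the divisor
\[
\Gamma:=(1-\e)D+\frac{\e s}{l}\dv(g)
\]
then defines an lc pair whose only lc place is $E$. Put $v:=\operatorname{ord}_E$. By Theorem \ref{BCHM}, applied to a slightly smaller multiple of $\Gamma$, the normal scheme $\cZ_v$ is of finite type. Formula \eqref{generator} holds for it.

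For $D'$ as in the statement, let $\cD'$ be the strict transform of $D'\times\A^1$. Since $A(v)=v(D')$, the birational morphism
\[
(\cZ_v,Z_v+\cD')\longrightarrow(Z\times\A^1,\,Z\times\{0\}+D'\times\A^1)
\]
is crepant, so the left side is lc. Take $D'=\Gamma$. The lc places of the right side are the Gauss extensions of $bv$ with value $b'$ on $z$. By \eqref{generator}, their log discrepancy for $(\cZ_v,Z_v)$ is $(b-b')A(v)$, which vanishes only for $Z_v$ itself. Thus $(\cZ_v,Z_v)$ is plt. By adjunction $Z_v$ is a cone, and $(Z_v,D_0')$ is lc for every $D'$.
\end{proof}

\subsection{From one level to all levels}
A {\it frame of level $l$} consists of algebraically independent $x_1,\ldots,x_{n+1}\in R_{le_1}$ and non-zero $x_{n+i}\in R_{le_i}$ for $2\leq i\leq N$. These $d$ elements are algebraically independent. A $\Lambda$-homogeneous polynomial in them is a form in $x_1,\ldots,x_{n+1}$ times a monomial in the others, so it is a product of at most $N$ elements of pure weight.
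\begin{lem}\label{relation}
For every $l$ there is $b$ such that, for a cone with a frame of level $l$, every non-zero $g\in R_m$ with $m\neq0$ satisfies
\[
P_0(x)+P_1(x)g+\cdots+P_b(x)g^b=0,
\]
where $P_0\neq0$ and the $P_j$ are $\Lambda$-homogeneous polynomials of ordinary degree at most $b|m|$. If $dx_1\wedge\cdots\wedge dx_d=J\Omega$, then every divisorial $v\geq0$ satisfies
\begin{equation}\label{jacobian}
v(g)\leq b|m|\,\big(A(v)+v(J)\big).
\end{equation}
\end{lem}
\begin{proof}
The polynomials $P(x,y)$ of degree at most $b|m|$ in $x$ and at most $b$ in $y$ form a space of dimension at least $b(b|m|)^d/d!$. The elements $P(x,g)$ lie in the part of $R$ of degree at most $(|le_1|+1)b|m|$, which has dimension at most $C(b|m|)^d$ with $C=C(l)$. For $b>d!\,C$ there is thus a relation. Take a homogeneous component and divide by a power of $g$.

Let $u$ be the restriction of $v$ to $\C(x)$. Then $A_{\A^d}(u)=A_{J\Omega}(v)=A(v)+v(J)$. The log canonical threshold of a polynomial on $\A^d$ is at least the inverse of its degree. Since $g$ divides $P_0(x)$ in $R$, we get $v(g)\leq u(P_0)\leq b|m|A_{\A^d}(u)$.
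\end{proof}
Note that $J$ is a non-zero element of $R$ whose weight depends only on $l$.
\begin{lem}\label{izumi}
For every $p$ there is $C$ such that, for $Z\in\cF_p$ and $v\in\Val$:
\begin{enumerate}
\item $\|v\|\leq CA(v)$ if $v\geq0$.
\item $\|v\|\leq C\sum_i\int_\R|s|\,d\nu_{[i]}(v)(s)$.
\end{enumerate}
\end{lem}
\begin{proof}
The ring $\bigoplus_kR_{ke_i}$ is generated by the generators of $R$ which it contains. So $Z$ has a frame whose level depends only on $p$. By constructibility $\lct(Z;J)$ is bounded below on $\cF_p$. Then \eqref{jacobian} gives $\lct(Z;g)\geq1/(C|m|)$, which is (1).

For (2), let $I$ be the $i$-th integral, and let $g\in R_{le_i}$ have $v(g)=ls_0$. The inclusion $g^{k/2l}R_{ke_i/2}\subset R_{ke_i}$ shows that $\nu_{[i]}(v)$ dominates $2^{-n}$ times its own image under $s\mapsto(s_0+s)/2$. Hence $I\geq2^{-n-1}(|s_0|-I)$, which proves the estimate in pure weights. For general $g$, two terms of the relation in Lemma \ref{relation} have the same valuation. So $|v(g)|\leq2\max_{P_j\neq0}|v(P_j(x))|$, and we are reduced to pure weights.
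\end{proof}

\begin{prop}\label{finitelevel}
For every $c>0$ there are $p$ and $k_0$ with the following property. Let $k$ be a positive multiple of $k_0$, and let $T$ be a torus of a cone $Z$. Suppose that $(Z,cD)$ is lc for every basis divisor $D$ at level $k$, with $t=1$, which is given by $T$-eigenbases. Then $Z\in\cF_p$.
\end{prop}
\begin{proof}
Below, the constants depend only on $c$.

{\bf Step 1.} Let $g\in R_{le_i}$ be a $T$-eigenvector, where $2l$ divides $k$. Multiply an eigenbasis of $R_{ke_i/2}$ by $g^{k/2l}$, and complete it to an eigenbasis of $R_{ke_i}$. For large $k$, a basis divisor containing it satisfies $D\geq2^{-n-2}l^{-1}\dv(g)$. Put $c':=2^{-n-2}c$. Given $l_0$, we can thus choose $k_0$ so that, by Borel's theorem,
\begin{equation}\label{purebound}
\lct(Z;g)\geq c'/l\quad\text{for all }0\neq g\in R_{le_i},\ 0<l\leq l_0.
\end{equation}
The next step determines $l_0$.

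{\bf Step 2.} Fix $l$ such that all $h(le_i)$ are positive and $\mu^{n-1}<h(le_1)$, where $\mu:=\lfloor dl/c'\rfloor+1$. Suppose that the image of the rational map given by $R_{le_1}$ has dimension at most $n-1$. Vanishing to order $\mu$ at a general point of the image imposes at most $\mu^{n-1}$ conditions. Some non-zero $g\in R_{le_1}$ then has multiplicity at least $\mu$ at a smooth point of $Z$, and $\lct(Z;g)\leq d/\mu<c'/l$. This contradicts \eqref{purebound} if $l_0\geq l$. So $Z$ has a frame of level $l$.

By Lemma \ref{relation}, $J$ is constant or divides a product of at most $N$ pure elements of bounded degree. Take $l_0$ so large that \eqref{purebound} applies to these elements. Then $v(J)\leq CA(v)$ for all $v\geq0$. Now \eqref{jacobian} gives, with a new constant $C\geq1$,
\[
\lct(Z;g)\geq\frac{1}{C|m|}\quad\text{for all }m\neq0,\ 0\neq g\in R_m.
\]

{\bf Step 3.} Let $\bar Z:=\Proj R[x_0]$ with $x_0$ of degree one, and let $H:=\{x_0=0\}$. The action of $\C^*$ on $Z\times\A^1$ is free in codimension one. So $\bar Z$ is a klt Fano variety with $-K_{\bar Z}\sim(a+1)H$, whose volume is determined by $h$. Its $\alpha$-invariant can be tested on the eigenvectors $gx_0^j$ of $\T\times\C^*$, and hence is at least $1/(C(a+1))$.

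By Jiang's theorem \cite[Theorem 1.3]{Jia20}, klt Fano varieties of fixed dimension whose volume and $\alpha$-invariant are bounded below form a bounded family. Their Cartier indices are then bounded \cite[Lemma 2.24]{Bir19}, and $jH$ is base point free for a uniform $j$ \cite{Kol93}. So $R$ has a system of parameters in $R_{(j)}$. The quotient by it is Artinian and Gorenstein, with socle in degree $dj-a$. Thus $R$ is generated in degrees at most $dj$.
\end{proof}

\subsection{Proof of Theorem \ref{introbdd}}
We prove a marked and equivariant version.
\begin{thm}\label{bdd}
For every $p$ and $t_0>0$ there is $p'$, independent of $q$, with the following property. Suppose that $Z\in\cF_p$, $t\geq t_0$, and $(Z,f)$ is not $t$-semistable. Then for every torus $T$ of $(Z,f)$ there is a $T$-invariant special valuation $v$ with $\beta_t(v)<0$ and $Z_v\in\cF_{p'}$.
\end{thm}
\begin{proof}
A basis divisor has total weight $\kappa$. So Lemma \ref{izumi} (1) gives $\delta^{(k)}\geq c$ for some $c=c(p)>0$. Let $p'$ and $k_0$ be given by Proposition \ref{finitelevel} for the constant $ct_0$. By Lemma \ref{threshold}, we can choose a multiple $k$ of $k_0$ with $(1+\e_k)\delta^{(k)}<1$, and a divisor $D$ given by $T$-eigenbases which computes $\delta^{(k)}$. Apply Lemma \ref{degenerate} to $\delta^{(k)}D$. The resulting valuation satisfies
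\[
0<A(v)=\delta^{(k)}v(D)\leq(1+\e_k)\delta^{(k)}\Big(tS(v)+(1-t)\frac{v(f)}q\Big),
\]
and so $\beta_t(v)<0$.

Any bases of the $\gr_vR_{ke_i}$ which are homogeneous for the new grading lift to bases compatible with $v$. Their basis divisor $D'$ has $v(D')\geq v(D)$. Since $(Z,\delta^{(k)}D')$ is lc, it follows that $A(v)=\delta^{(k)}v(D')$. By Lemma \ref{degenerate}, $(Z_v,\delta^{(k)}D_0')$ is lc. Drop the marking and apply Proposition \ref{finitelevel} to $Z_v$, with the torus generated by $\T$ and $\C^*$.
\end{proof}

%==============Section 4==========================
\section{Existence of the good moduli space}\label{secgms}
For $t<1$ and fixed $q$, let $\cM_t$ be the stack of $t$-semistable marked cones. Let $\cM_1:=\cM$ be the stack of unmarked semistable cones.

\subsection{Boundedness and openness}
\begin{prop}\label{open}
For every $t_0>0$ there is $p$ such that all $t$-semistable cones with $t\geq t_0$ lie in $\cF_p$. Moreover, $t$-semistability is an open condition.
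\end{prop}
\begin{proof}
The first claim follows from Lemma \ref{threshold} (3) and Proposition \ref{finitelevel} with $c=t_0/2$. Now let $p$ be arbitrary. By Theorem \ref{bdd} and Lemma \ref{fan}, a marked cone in $\cF_p$ fails to be $t$-semistable exactly when it has a representative $\bx$ in the parameter space $U$ for $p'$ with $\bx_\rho\in U$ and $\beta_t(\bx,\rho)<0$ for some $\rho\in\Xi$. This is a constructible condition. By Lemma \ref{threshold}, $t$-semistability is preserved under generization.
\end{proof}
So $\cM_t$ is of finite type with affine diagonal. The next lemma is the analogue of \cite[Lemma 3.1]{LWX21}.
\begin{lem}\label{zeroweight}
If $(Z,f)$ is $t$-semistable and $v$ is special with $\beta_t(v)=0$, then the marked cone $Z_v$ is $t$-semistable.
\end{lem}
\begin{proof}
Otherwise Theorem \ref{bdd} gives a destabilizing special valuation of $Z_v$ which is invariant under $\C^*$. For large $p$, the two successive degenerations are realized by a point $\bx$ and diagonal cocharacters $\zeta$, $\zeta'$. For $j\gg0$ we have $\bx_{j\zeta+\zeta'}=(\bx_\zeta)_{\zeta'}$. Hence $\beta_t(\bx,j\zeta+\zeta')=j\beta_t(v)+\beta_t(\bx_\zeta,\zeta')<0$, a contradiction.
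\end{proof}

\subsection{Extension in codimension two}
Let $O$ be a discrete valuation ring essentially of finite type over $\C$, with uniformizer $\pi$. Let $B$ be one of
\[
\text{(I)}\quad\Spec O[z],\ \text{with }y:=\pi,\qquad\qquad\text{(II)}\quad\Spec O[y,z]/(yz-\pi).
\]
Let $\C^*$ act with weight $-1$ on $z$ and trivially on $O$. Put $o:=\{y=z=0\}$ and $B^\circ:=B\setminus o$. By Alper, Halpern-Leistner and Heinloth \cite[Theorem A and Remark 5.5]{AHH23}, a stack of finite type over $\C$ with affine diagonal has a separated good moduli space if every equivariant family over $B^\circ$ extends uniquely to $B$. This property is called $\Theta$-reductivity in case (I) and S-completeness in case (II).
\begin{thm}\label{gms}
The stack $\cM_t$ is $\Theta$-reductive and S-complete. Hence it has a separated good moduli space $M_t$.
\end{thm}
\begin{proof}
Let $\cY^\circ\to B^\circ$ be an equivariant family in $\cM_t$. The only possible extension is $\cY:=\Spec\cR$, where $\cR:=H^0(\cY^\circ,\cO)$. Each $\cR_m$ is a graded reflexive module on the regular surface $B$, so it is free with a $\C^*$-homogeneous basis. In the same way, $\cK$ and $\cN$ have homogeneous generators $\Omega$ and $f$. Let $\cD^{(k)}$ be the divisor formed from $f$ and from any such bases of the $\cR_{ke_i}$. It restricts to a basis divisor on each fiber over $B^\circ$. As $B^\circ$ has three orbits, Lemma \ref{threshold} and inversion of adjunction give $c_k\leq1$ with $c_k\to1$ such that
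\begin{equation}\label{lcopen}
\big(\cY^\circ,\ \dv(yz)+c_k\cD^{(k)}\big)\quad\text{is lc}.
\end{equation}

{\bf Step 1: an inequality over $o$.} Let $\theta$ be the product of $\Omega$ with an invariant generator of $\omega_B(\dv(yz))$. For $\T\times\C^*$-invariant divisorial valuations $w$, put
\[
\gamma_k(w):=A_\theta(w)-w(\cD^{(k)}).
\]
By \eqref{twist}, $\gamma_k$ is invariant under $\T$-twists. The twist by $s\in\Q$ along $\C^*$ adds $sb_k$ to it, where $b_k$ is the weight of $\Omega$ minus that of the equation of $\cD^{(k)}$. We claim that
\begin{equation}\label{liminf}
\liminf_{k\to\infty}\gamma_k(w)\geq0\quad\text{whenever $w$ has a center on $B$.}
\end{equation}
If this center is in $B^\circ$, then a $\T$-twist of $w$ has a center on $\cY^\circ$, and \eqref{liminf} follows from \eqref{lcopen}.

Let $w_y$, $w_z$ be the orders along the prime divisors $\{y=0\}$, $\{z=0\}$ of $\cY^\circ$. Then $\gamma_k(w_y)=\gamma_k(w_z)=0$. The twist of $w_z$ by $1$ lies over $B^\circ$. So does the twist by $-1$ of $w_z$ in case (I), and of $w_y$ in case (II). Hence $b_k\to0$. For general $w$, the twist by $s=w(z)$ lies over $\{z\neq0\}$, and \eqref{liminf} follows.

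{\bf Step 2: finite generation.} Write $\cR[1/z]=\cR'[z^{\pm1}]$, where $\cR'$ is the invariant part. Thus $\cZ':=\Spec\cR'$ is the family over $\{z=1\}=\Spec O$. The valuation $w_z$ is the Gauss extension of its restriction $u$ to $\cR'$, and
\[
\cR=\bigoplus_{j\in\Z}z^{-j}\{g\in\cR'\mid u(g)\geq j\}.
\]
After changing the $\C^*$-action by a cocharacter of $\T$, we may assume that $u$ is positive in positive degrees. It is then a divisorial valuation with a center on $\cZ'$. Evaluating $\gamma_k$ on the twist of $w_z$ by $1$, we find
\[
A_{\cZ',\dv(\pi)}(u)-u(\cD^{(k)}|_{\cZ'})=b_k.
\]
So the log discrepancy of $u$ for the lc pair $(\cZ',\dv(\pi)+c_k\cD^{(k)}|_{\cZ'})$ tends to zero. Scaling the boundary down slightly makes the pair klt. By Theorem \ref{BCHM}, $\cR$ is finitely generated.

Now $\cY$ is normal and flat over $B$. Its fiber $Y_o=\Spec R_o$ has Hilbert function $h$, and so it has codimension two. Therefore $K_{\cY}\sim0$, and $A_\theta$ is the log discrepancy of $(\cY,\dv(yz))$. By \eqref{liminf} this pair is lc. It follows that $\cY$ is klt, and that $\cY$ and $Y_o$ are Gorenstein.

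{\bf Step 3: every lc center in $Y_o$ has dimension $d$.} Suppose that an invariant lc place $w$ has a center in $Y_o$ of smaller dimension, with ideal $\fp\subset\cR$. If $\bigoplus_k(\cR/\fp)_{ke_i}$ had dimension $n+1$ for all $i$, then $\cR/\fp$ would contain $d$ algebraically independent elements, as in the definition of a frame. So for some $i$ this dimension is at most $n$. Put $P:=\bigoplus_k(R_o)_{ke_i}$. By prime avoidance there is a homogeneous $g\in P\cap\fp R_o$ with $\dim P/(g)\leq n$. Then
\[
\dim\big(R_o/\fp^jR_o\big)_{ke_i}\leq\dim\big(P/(g^j)\big)_{ke_i}\leq Cjk^{n-1}.
\]
Take $j=\lfloor\eta k\rfloor$ with $\eta>0$ small. By Nakayama's lemma, $\cR_{ke_i}$ has a homogeneous basis with at least half of its elements in $\fp^j$. For these bases $\liminf_k w(\cD^{(k)})>0$. Since $A_\theta(w)=0$, this contradicts \eqref{liminf}.

{\bf Step 4: the central fiber.} An intersection of lc centers is a union of lc centers. So the components of $Y_o$ are lc centers, and by Step 3 they are disjoint. They all contain the vertex, so $Y_o$ is irreducible and is a minimal lc center. At its generic point, $\cY$ is a Du Val surface germ. This germ is regular, because a crepant divisor would have negative log discrepancy for $(\cY,\dv(yz))$. As the pair is lc, $y$ and $z$ are local coordinates there. Thus $Y_o$ is generically reduced, and hence reduced. A minimal lc center is normal with rational singularities \cite[Theorem 7.2]{FG12}. So the geometric fiber over $o$ is a cone.

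If $t<1$, apply \eqref{liminf} to an lc place with center $Y_o$. This shows that $f$ does not vanish identically on $Y_o$, so the marking extends. Finally, the family over $\{y=0\}\simeq\A^1$ degenerates a $t$-semistable cone to $Y_o$ with $\beta_t=\lim b_k=0$. By Lemma \ref{zeroweight}, $Y_o$ is $t$-semistable.
\end{proof}

%==============Section 5==========================
\section{Polystability and CKE metrics}\label{secpoly}
\subsection{A uniform estimate}
\begin{lem}\label{closed}
A semistable cone is a closed point of $\cM$ if and only if it is polystable. If it is not closed, then for every torus $T$ of $Z$ there is a $T$-invariant special $v$ with $\beta(v)=0$ and $Z_v\not\simeq Z$.
\end{lem}
\begin{proof}
Closed points are polystable by Lemma \ref{zeroweight}. Write $\cM=[U/G_p]$. The map $U\to M$ is affine. By Kempf's theorem \cite{Kem78}, a point fixed by $T$ degenerates to the closed orbit in its fiber along a cocharacter which commutes with $T$. Its weight is zero, because $\Fut$ vanishes on the semistable limit.
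\end{proof}

\begin{prop}\label{uniform}
There is a constant $C$, depending only on $h$, with the following property. Let $Z$ be polystable and let $T$ be a maximal torus of $Z$. Then every $T$-invariant $v\in\Val$ has a $T$-twist with
\[
\|v_\xi\|\leq C\beta(v).
\]
\end{prop}
\begin{proof}
We first find a uniform $\e\in(0,1/2)$ such that $(Z,f)$ is $(1-\e)$-semistable for every $q$ and every non-zero $f$ of $T$-weight $q\kappa_T$. Suppose that this fails for some $\e$. Take $p$ with $\cM\subset\cF_p$, and let $v$ be given by Theorem \ref{bdd} with $t_0=1/2$. Realize $v$ by $\bx\in U_{p'}$ and $\zeta$, with $T$ diagonal. Apply Lemma \ref{fan} to the unmarked space $U_{p'}$, and let $T'$ be the torus of $Z_v$ generated by $T$ and the $\rho$ which occur. If $\alpha$ is the weight of a non-zero $T'$-component of the initial term of $f$, then
\begin{equation}\label{perturb}
0>\beta_{1-\e}(v)=\sum c_\rho\Big((1-\e)\beta(\bx,\rho)+\e\big\langle\kappa_{T'}-\tfrac{\alpha}{q},\rho\big\rangle\Big).
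\end{equation}
If $\beta(\bx,\rho)=0$, then $\bx_\rho$ represents $Z$ and is fixed by $T$ and $\rho$. By maximality $\rho$ lies in $T$, and so the pairing in \eqref{perturb} vanishes. Otherwise $\beta(\bx,\rho)$ is bounded below by a positive constant, by Lemma \ref{fan}. The pairing is uniformly bounded, because $\langle\kappa_{T'},\rho\rangle$ takes finitely many values and $\alpha$ is the weight of a monomial with at most $qa$ factors. So \eqref{perturb} is impossible for uniformly small $\e$.

Now let $v$ be any $T$-invariant element of $\Val$. On the rational points of the $T$-weight cone of $R$ define
\[
G(\alpha):=\sup\{v(g)/j\mid g\neq0\text{ has $T$-weight }j\alpha\}.
\]
This function is finite, homogeneous and concave. What we have proved says that
\begin{equation}\label{reduced}
\beta(v)\geq\e\big(G(\kappa_T)-S(v)\big).
\end{equation}
A non-zero $\xi$ in the dual of the weight cone twists the trivial valuation to a non-trivial one with a center on $Z$, so $\langle\kappa_T,\xi\rangle>0$ by \eqref{twist}. Thus $\kappa_T$ is an interior point, and $G$ has a supporting linear function $-\xi$ there. Replace $v$ by $v_\xi$, which does not change $\beta(v)$. Then $G\leq0$ and $G(\kappa_T)=0$. The measures $\nu_{[i]}(v)$ are now supported in $(-\infty,0]$, and \eqref{reduced} reads $\beta(v)\geq\e\sum_i\int|s|\,d\nu_{[i]}(v)$. Apply Lemma \ref{izumi} (2).
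\end{proof}

\subsection{Comparison with CKE metrics}
Let $(X,(L_{[i]}))$ be a decomposed Fano manifold, and let $\bar T\subset\Aut_0(X)$ be a maximal torus. We write $S_L(u)$ for the expected vanishing order \cite{BJ20} of $L$ along a valuation $u$.
\begin{thm}[{\cite[Theorem 1.1]{FH24}}]\label{FH}
A CKE metric exists if and only if the coupled Futaki character of $\bar T$ vanishes and
\[
\inf_u\,\sup_\xi\,\frac{A_X(u_\xi)}{\sum_iS_{L_{[i]}}(u_\xi)}>1.
\]
Here $\xi$ runs over the real cocharacters of $\bar T$, and $u$ over the $\bar T$-invariant valuations of finite log discrepancy which are not twists of the trivial valuation.
\end{thm}
In \cite{FH24} the metric is required to be invariant under the compact part of $\bar T$. This can be arranged by an automorphism, by the Matsushima type theorem of \cite{HN19}.
\begin{prop}\label{cke}
$(X,(L_{[i]}))$ admits a CKE metric if and only if its cone is polystable.
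\end{prop}
\begin{proof}
An open subset of $Z$ is a $\T$-torsor over $X$, and $\bar T=T/\T$ for a maximal torus $T$ of $Z$. Every $v\in\Val$ is a $\T$-twist of the valuation $\sum g_m\mapsto\min u(g_m)$, where $u$ is the restriction of $v$ to $X$. Hence
\[
\beta(v)=A_X(u)-\sum_iS_{L_{[i]}}(u),\qquad\sum_iS_{L_{[i]}}(u)\leq2a\|v\|.
\]
Restriction commutes with twists, and $\Fut$ is the coupled Futaki character up to sign. If $Z$ is polystable, Proposition \ref{uniform} bounds the infimum in Theorem \ref{FH} below by $1+(2aC)^{-1}$.

Conversely, suppose that a CKE metric exists. By Theorem \ref{FH}, $\beta(v)\geq0$ for $T$-invariant $v$, with equality only for twists of the trivial valuation. For these, $\gr_vR\simeq R$. So $Z$ is semistable by Theorem \ref{bdd}, and polystable by Lemma \ref{closed}.
\end{proof}

%==============Section 6==========================
\section{Properness}\label{secproper}
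In this section $O$ is the local ring of a point on a smooth complex curve, and $K$ is its fraction field. A {\it filling} of a cone over $K$ is a family over $O$ with this generic fiber, possibly after a finite base change.

\subsection{The starting point of the continuity method}
The first lemma is the equivariant log version of the theorem of Li-Xu \cite{LX14}. We include the argument.
\begin{lem}\label{filling}
Every cone over $K$ has a filling.
\end{lem}
\begin{proof}
Let $(W,\Delta)$ and $L$ be as in \eqref{coneformula}, and let $\sigma\colon Y\to W$ be a log resolution with reduced exceptional divisor $E$. Put $\Gamma:=\sigma_*^{-1}\Delta+(1-\e)E$. Choose an ample $H=-\sigma^*(K_W+\Delta)-G$ with $G\geq0$ exceptional. For small $\e$ and $G$, the divisor $K_Y+\Gamma+H$ is $\Q$-linearly equivalent to an effective divisor with support $E$.

After a base change, take an equivariant semistable model $\cY$ of $(Y,\Gamma)$ on which $H$ extends to an ample $\Q$-divisor. Perturb $H$ by a small general vertical divisor. After subtracting a multiple of the central fiber $Y_0$, we have $K_\cY+\Gamma+H\sim_\Q F\geq0$, where the support of $F$ consists of the closure of $E$ and all components of $Y_0$ but one. Take $H$ general in its class, and run the $(K_\cY+\Gamma+H)$-MMP over $O$ \cite{BCHM10}. It is equivariant and contracts only components of $F$. On the resulting model $F$ is semiample. It has no horizontal part, since its Iitaka dimension on $Y$ is zero, and then it vanishes by Zariski's lemma. So the central fiber is now integral, and the pair with boundary $\Gamma+H+Y_0$ is plt with $\Q$-trivial log canonical divisor.

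The ample model of $H$ is therefore an equivariant model $\cW$ of $W$ such that $W_0$ is integral, $(\cW,\Delta+W_0)$ is plt and $-(K_\cW+\Delta)$ is ample. The closure $\cL$ of $L$ satisfies $a\cL\sim_\Q-(K_\cW+\Delta)$. Put $\cZ:=\Spec\bigoplus_jH^0(\cW,\lfloor j\cL\rfloor)$. It is a flat $\Lambda^+$-graded model with integral central fiber $Z_0$. So $\omega_\cZ$ is generated by $\Omega$ times a power of the uniformizer. By \eqref{coneformula} over $O$, the pair $(\cZ,Z_0)$ is plt. Thus $Z_0$ is a cone.
\end{proof}

\begin{lem}\label{start}
Every cone has a marking which makes it $t_0$-semistable for some $t_0\in(0,1)$.
\end{lem}
\begin{proof}
Take $q\geq2$ such that $R_{q\kappa}$ generates $\bigoplus_jR_{jq\kappa}$. Let $\fb\subset R$ be the ideal generated by $R_{q\kappa}$, and put $\tau(v):=q^{-1}\min v(R_{q\kappa})$. If the $g_j\in R_{m_j}$ generate $R$, then
\[
\tau(v)=\min\Big\{\sum c_jv(g_j)\ \Big|\ c_j\geq0,\ \sum c_jm_j=\kappa\Big\}.
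\]
By linear programming duality, every $v\in\Val$ has a $\T$-twist with $v\geq0$ and $\tau(v)=0$. Since $A-\tau$ is invariant under these twists, $A\geq\tau$. That is, $(Z,\fb^{1/q})$ is lc. By Bertini's theorem on a log resolution of $\fb$, a general $f\in R_{q\kappa}$ satisfies $v(f)-q\tau(v)\leq A(v)-\tau(v)$ for all $v\geq0$.

When $v\geq0$ and $\tau(v)=0$, we thus have $v(f)\leq A(v)$. Also $S(v)\leq CA(v)$ by Lemma \ref{izumi}. So $\beta_t(v)\geq(1/2-tC)A(v)$, which is non-negative for small $t$.
\end{proof}

\subsection{Crossing the walls}
\begin{thm}\label{proper}
Every semistable cone over $K$ has a filling with semistable central fiber. Hence $M$ is proper.
\end{thm}
\begin{proof}
Take any filling, mark its central fiber by Lemma \ref{start}, and lift the marking over $O$. The marked generic fiber is $t_0$-semistable by openness, and it is $1$-semistable. As $\beta_t$ is affine in $t$, it is $t$-semistable for all $t\in[t_0,1]$.

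Let $p$ be given by Proposition \ref{open}, and $p'$ by Theorem \ref{bdd}. Apply Lemma \ref{fan} to the marked parameter space for $p'$. Only finitely many affine functions $t\mapsto\beta_t(\bx,\rho)$ with $\rho\in\Xi$ occur, and they have rational coefficients. Choose rational numbers $t_0<t_1<\cdots<t_l=1$ which include all their isolated zeros in $[t_0,1]$. Suppose that there is a marked filling with $t_j$-semistable central fiber, for some $j<l$. We produce one for $t_{j+1}$.

Write $\cM_{t_j}=[U/G]$, so that $U\to M_{t_j}$ is an affine good quotient. Apply geometric invariant theory with the linearization $\lambda_{t_{j+1}}$, \'etale locally on $M_{t_j}$. This gives an open set $U'\subset U$ with a good quotient $M'$ which is projective over $M_{t_j}$. By the Hilbert-Mumford criterion, a point lies in $U'$ if and only if $\beta_{t_{j+1}}\geq0$ for all of its degenerations whose central fiber is $t_j$-semistable.

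The generic fiber lies in $U'$. Hence the map $\Spec O\to M_{t_j}$ lifts to $M'$. After a finite base change it lifts further to a filling in $[U'/G]$, because good moduli space maps satisfy the existence part of the valuative criterion \cite[Theorem A.8]{AHH23}.

It remains to see that a point of $U'$ is $t_{j+1}$-semistable. If it is not, Theorem \ref{bdd} and Lemma \ref{fan} give a representative $\bx$ and $\rho\in\Xi$ with
\[
\beta_{t_{j+1}}(\bx,\rho)<0\leq\beta_{t_j}(\bx,\rho).
\]
By the choice of the $t_j$, the right side is zero. So $\bx_\rho$ is $t_j$-semistable by Lemma \ref{zeroweight}, which contradicts the description of $U'$. After $l$ steps we reach $t=1$.
\end{proof}

%==============Section 7==========================
\section{Projectivity}\label{secproj}
\subsection{Slopes and valuations}
Let $\cR$ be a family of cones over a smooth projective curve $B$ with function field $K$. Let $Z=\Spec R$ be its geometric generic fiber, and let $T$ be a torus of $Z$ which acts on the whole family. For non-zero $g\in R_{(j)}$, let $\mu(g)$ be the largest slope at which $g$ appears in the Harder-Narasimhan filtration of $\cR_{(j)}$. This filtration is $T$-invariant, and $\mu(gg')\geq\mu(g)+\mu(g')$ since the characteristic is zero.

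Let $(\cW,\Delta,\cL)$ be the relative Demazure data of $\cR$, and let $F$ be the class of a fiber of $\cW\to B$. The fibers are normal, and
\[
K_{\cW/B}+\Delta+a\cL\equiv(\deg\cK)F.
\]
Put $\mu_0:=\sup\{s\mid\cL-sF\text{ is nef}\}$.

We use the following semipositivity theorem \cite[Proposition 6.3]{CP21}. Let $\Gamma\geq0$ be a $\Q$-divisor on $\cW$ which is klt on the general fiber, and let $H$ be a Cartier divisor such that $H-K_{\cW/B}-\Gamma$ is nef and relatively ample. Then the direct image of $\cO(H)$ is nef. By passing to finite covers of $B$, we may also twist by rational multiples of $F$.

\begin{lem}\label{HN}
The following properties hold:
\begin{enumerate}
\item For every $\eta>0$ there is a $T$-invariant $v\in\Val$ on $Z$ such that
\[
v\geq\mu\ \text{ on each }R_m,\qquad A(v)\leq\deg\cK+\eta,\qquad\mu_0\geq-\|v\|-\eta.
\]
\item If $\mu_0\geq0$, then $\mu_{\min}(\cR_m)\geq-\deg\cK$ for all $m$.
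\end{enumerate}
\end{lem}
\begin{proof}
Put $b:=\deg\cK-a\mu_0$, and let $j$ be large and divisible. Suppose that $\cD\equiv c(\cL-sF)$ is effective and that $\Delta+\cD$ is klt on the general fiber. Then
\[
j\cL-K_{\cW/B}-\Delta-\cD\equiv(j+a-c)(\cL-\mu_0F)+\big(j\mu_0-b+c(s-\mu_0)\big)F.
\]
Semipositivity, with $\mu_0$ approximated from below, gives the first inequality in
\begin{equation}\label{semipos}
j\mu_0-b+c(s-\mu_0)\leq\mu_{\min}(\cR_{(j)})\leq j\mu_0.
\end{equation}
The second one holds because $\cO(j\cL)$ is a quotient of the pull-back of $\cR_{(j)}$. The case $\cD=0$ shows that $b\geq0$.

(2) Apply \eqref{semipos} with $\cD=0$ to $\cR[x_0]$, where $x_0$ has degree one. This does not change $\cK$. The polarization is the effective divisor $\{x_0=0\}\simeq\cW$, whose restriction to itself is $\cL$. So it is nef, and we get $\mu_{\min}(\bigoplus_{l\leq j}\cR_{(l)})\geq-\deg\cK$.

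(1) Take a rational $s=\mu_0+\eta'$ with $0<\eta'\leq\eta/(a+1)$. On the geometric generic fiber $W$, let $\fa_j$ be the base ideal of the sections $g\in R_{(j)}$ with $\mu(g)>js$. These ideals form a graded sequence. If they all vanish, then $\mu(g)\leq s|m|$ on $R_m$, and the valuation $v(g)=s|m|$ has the required properties.

Otherwise, let $c<j\lct(W,\Delta;\fa_j)$ be a positive rational number. The ideal $\fa_j$ is generated by a subbundle $E\subset\cR_{(j)}$ with $\mu_{\min}(E)>js$. For large divisible $l$, the twist of $\operatorname{Sym}^lE$ by a divisor of degree $-ljs$ is globally generated. By Bertini's theorem, $c/(lj)$ times the divisor of a general section is a divisor $\cD$ as above. So \eqref{semipos} gives $c\eta'\leq b$, and hence $\lct(\fa_\bullet)\leq b/\eta'$. This threshold is the infimum of $A_{W,\Delta}(u)/u(\fa_\bullet)$ \cite{JM12, BJ20}. So there is a valuation $u$ on $W$ with
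\[
u(\fa_j)\geq j\eta'\ \text{ for all }j,\qquad A_{W,\Delta}(u)\leq b+\eta'.
\]
Let $v$ be defined by $u$ and $s$ as in \eqref{coneformula}. Then $A(v)\leq\deg\cK+\eta$.

Let $g\in R_{(l)}$ have $\mu(g)=l(\mu_0+\sigma)$. We claim that $v(g)\geq\mu(g)$. This is clear if $\sigma\leq\eta'$. Otherwise take a large divisible $j$, and the largest divisible $j'$ with $\eta'(jl+j')<jl\sigma-b$. Choose $g'\in R_{(j')}$ with $u(g')=0$. By \eqref{semipos} we have $\mu(g')\geq j'\mu_0-b$, so that $\mu(g^jg')>(jl+j')s$. Hence
\[
ju(g)\geq\eta'(jl+j')=jl\sigma-O(1).
\]
Letting $j\to\infty$ gives $u(g)\geq l\sigma$, which proves the claim.

Finally, replace $v$ by $\sum g_\alpha\mapsto\min_\alpha v(g_\alpha)$, where the $g_\alpha$ are the $T$-components. This is a pointwise limit of $T$-translates of $v$. So it is a valuation, and $A$ does not increase, by lower semicontinuity. It still dominates $\mu$. Its minimum on $R_{(j)}$ is still $js$, so $\|v\|\geq|s|$.
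\end{proof}
Comparing the jumping numbers of $v$ and $\mu$ on $R_{ke_i}$, we see that $S_{[i]}(v)\geq\deg\cS_{[i]}$, and that
\begin{equation}\label{nef}
\deg\lambda+\eta\geq\beta(v)+\sum_i\big(S_{[i]}(v)-\deg\cS_{[i]}\big).
\end{equation}
If $Z$ is semistable, all the terms on the right are non-negative. In particular $\deg\lambda\geq0$.

\subsection{A height estimate}
Closed points of $\cM$ have reductive stabilizers with boundedly many components, and $\Fut$ vanishes on their tori. So a multiple of $\lambda$ descends to $M$ \cite[Theorem 10.3]{Alp13}. We keep the notation $\lambda$.

Fix $p$ with $\cM\subset\cF_p$, and the Pl\"ucker embedding of $U_p$. Degrees and slopes on a finite cover of $B$ are divided by the degree of the cover. The {\it height} of a point of $U_p(\bar K)$ is the degree, in this sense, of the corresponding map to projective space.
\begin{prop}\label{height}
There is a constant $C$, depending only on $h$, with the following property. Let $B\to M$ be a map from a smooth projective curve. Then $\deg_B\lambda\geq0$, and for every $e>\deg_B\lambda$ the generic point of $B$ lifts to a semistable point of $U_p(\bar K)$ of height at most $Ce$.
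\end{prop}
\begin{proof}
{\bf Step 1: the family.} Lift the generic point to a polystable cone $Z$. After a finite cover, it is defined over $K$ and has a split maximal torus $T$. By Theorem \ref{proper}, applied at finitely many points, it extends to a family in $\cM$ after a further cover.

A cocharacter of $T$ filters each $\cR_m$ by subbundles. The Rees algebra of this filtration is the extension constructed in case (I) of Theorem \ref{gms}. So the associated graded algebra is again a family in $\cM$. It has the same generic fiber, and the cocharacter acts on it. Repeating this for a basis of cocharacters, we may assume that $T$ acts on the family. The map to $M$ is unchanged, since $M$ is separated. By \eqref{nef}, $\deg_B\lambda\geq0$.

The family can be twisted by a rational cocharacter $\xi$ of $T$. For this, take $l$ with $l\xi$ integral and a line bundle $P$ of degree $1/l$ on a cover, and tensor the part of weight $\alpha$ by $P^{\langle\alpha,l\xi\rangle}$. This adds $\langle\alpha,\xi\rangle$ to $\mu$, and does not change the map to $M$.

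{\bf Step 2: the slopes.} The constants in $O(e)$ below depend only on $h$. Apply Lemma \ref{HN} with $\eta=e-\deg_B\lambda$. Then each term on the right of \eqref{nef} lies in $[0,e]$. By Proposition \ref{uniform}, $\|v_\xi\|=O(e)$ for some $\xi$, which we may take rational. Twist the family by $\xi$. Now
\begin{equation}\label{upper}
\mu_{\max}(\cR_m)\leq O(e)|m|,\qquad\deg\cS_{[i]}=O(e),\qquad\deg\cK=O(e).
\end{equation}
So the mean of the absolute values of the slopes of $\cR_{ke_i}$ is $O(e)k$ for large $k$.

Apply Lemma \ref{HN} again, to the twisted family, and call the result $v'$. The jumping numbers of $v'$ on $R_{ke_i}$ dominate the slopes, and by \eqref{nef} the mean difference is $O(e)k$. Hence $\int|s|\,d\nu_{[i]}(v')=O(e)$. Lemma \ref{izumi} (2) gives $\|v'\|=O(e)$, and so $\mu_0\geq-O(e)$. A further twist, by $O(e)$ times the degree, makes $\mu_0\geq0$ and preserves \eqref{upper}. By Lemma \ref{HN} (2), all the slopes of $\cR_m$ are now $O(e)|m|$ in absolute value.

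{\bf Step 3: the bases.} Let $0<|m|\leq p$. Put $E:=\cR_m\oplus\cO_B$, let $l$ be its rank, and choose $b=O(e)$ such that its slopes lie in $(-b,b)$. On the projective bundle of lines in $E$, the class $\cO(1)+bF$ is ample, and its top self-intersection is $lb-\deg E\leq2lb$. General complete intersection curves of multiples of this class give a Zariski dense set of $\bar K$-points $[g:1]$ on which $\cO(1)$ has degree at most $2lb$. This degree bounds the polar divisor of $g$ as a rational section of $\cR_m$.

So on some cover we can choose bases of the $R_m$, for $0<|m|\leq p$, whose polar divisors have degree $O(e)$. They define a point of $U_p(\bar K)$. Its Pl\"ucker coordinates in each Grassmannian are wedge products of monomials of bounded length in these bases. They are rational sections of a bundle $\det\cR_{m'}$ of degree $O(e)$, with a common polar divisor of degree $O(e)$. Hence the height is $O(e)$.
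\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{families}}
\begin{proof}[Proof of Theorem \ref{main}]
The first assertion and (1) follow from Proposition \ref{open}, Theorem \ref{gms} and Lemma \ref{closed}. Item (2) is Theorem \ref{proper}.

(3) By the Nakai-Moishezon criterion for proper algebraic spaces \cite[Theorem 3.11]{Kol90}, it suffices to show that $(\lambda^s\cdot V)>0$ for every integral closed subspace $V\subset M$ of dimension $s>0$. Let $V'\to V$ be a birational map from a smooth projective variety, which is an isomorphism over a dense open set $V^\circ$. Let $H$ be very ample on $V'$.

The reduced preimage $Q$ of $V^\circ$ in $U_p$ is quasi-projective. On finitely many open sets covering $Q$, the map $Q\to V'$ followed by the embedding given by $H$ is defined by forms with complex coefficients. So this map multiplies heights by at most a constant. By Proposition \ref{height}, $\lambda$ is nef, and there is $c>0$ such that
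\[
(\lambda\cdot B)\geq c\,(H\cdot B)
\]
for every curve $B\subset V'$ which meets $V^\circ$. Apply this to general complete intersections of multiples of $H$ and of $\lambda+\e H$, and let $\e\to0$. We get $(\lambda^{j+1}\cdot H^{s-j-1})\geq c\,(\lambda^j\cdot H^{s-j})$ for $0\leq j<s$. Hence $(\lambda^s\cdot V)\geq c^s(H^s)>0$.

(4) By Lemma \ref{smooth}, the cones which do not come from manifolds form a closed subset of $\cM$. Its image in $M$ is closed. Let $M^{\CKE}$ be the complement. A closed point of $M$ lies in $M^{\CKE}$ if and only if its polystable cone comes from a manifold. We conclude by Lemma \ref{smooth} and Proposition \ref{cke}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{families}]
For suitable $r$, the direct images of the $\cL_m$ form a family of cones over $B$.

(1) The cones whose automorphism group has dimension greater than $N$ form a closed subset of $\cM$. A degeneration to a non-isomorphic cone increases this dimension. So the preimage in $\cM$ of the complement of its image consists exactly of the polystable cones whose automorphism group has identity component $\T$. This set is open in $\cF$, and Proposition \ref{cke} applies.

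(2) Here $\cK$ is trivial, and $\deg\cS_{[i]}=(\cL_{[i]}^{n+1})/((n+1)(L_{[i]}^n))$ by Riemann-Roch. So the sum in the statement is $-(n+1)\deg_B\lambda$. As $\lambda$ is ample, it is non-positive, and it vanishes exactly when $B\to M^{\CKE}$ is constant.
\end{proof}

%==============References==========================
\begin{thebibliography}{BCHM10}
\bibitem[Alp13]{Alp13} J. Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013).
\bibitem[ABHX20]{ABHX20} J. Alper, H. Blum, D. Halpern-Leistner and C. Xu, \emph{Reductivity of the automorphism group of K-polystable Fano varieties}, Invent. Math. \textbf{222} (2020).
\bibitem[AHH23]{AHH23} J. Alper, D. Halpern-Leistner and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. \textbf{234} (2023).
\bibitem[Aps26]{Aps26} D. Apsley, \emph{Positivity of the CM line bundle on weighted K-moduli spaces}, arXiv:2612.37453.
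\bibitem[ADL24]{ADL24} K. Ascher, K. DeVleming and Y. Liu, \emph{Wall crossing for K-moduli spaces of plane curves}, Proc. Lond. Math. Soc. \textbf{128} (2024).
\bibitem[Bir19]{Bir19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).
\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).
\bibitem[BHLX21]{BHLX21} H. Blum, D. Halpern-Leistner, Y. Liu and C. Xu, \emph{On properness of K-moduli spaces and optimal degenerations of Fano varieties}, Selecta Math. \textbf{27} (2021).
\bibitem[BJ20]{BJ20} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).
\bibitem[BLX22]{BLX22} H. Blum, Y. Liu and C. Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. \textbf{171} (2022).
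\bibitem[BLXZ25]{BLXZ25} H. Blum, Y. Liu, C. Xu and Z. Zhuang, \emph{Relative stability theory and properness of K-moduli spaces}, arXiv:2510.06197.
\bibitem[BLZ22]{BLZ22} H. Blum, Y. Liu and C. Zhou, \emph{Optimal destabilization of K-unstable Fano varieties via stability thresholds}, Geom. Topol. \textbf{26} (2022).
\bibitem[BX19]{BX19} H. Blum and C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. \textbf{190} (2019).
\bibitem[BC11]{BC11} S. Boucksom and H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. \textbf{147} (2011).
\bibitem[BHJ17]{BHJ17} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017).
\bibitem[CP21]{CP21} G. Codogni and Z. Patakfalvi, \emph{Positivity of the CM line bundle for families of K-stable klt Fano varieties}, Invent. Math. \textbf{223} (2021).
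\bibitem[DP20]{DP20} V. Datar and V. Pingali, \emph{On coupled constant scalar curvature K\"ahler metrics}, J. Symplectic Geom. \textbf{18} (2020).
\bibitem[Elk78]{Elk78} R. Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. \textbf{47} (1978).
\bibitem[FG12]{FG12} O. Fujino and Y. Gongyo, \emph{On canonical bundle formulas and subadjunctions}, Michigan Math. J. \textbf{61} (2012).
\bibitem[FH24]{FH24} K. Fujita and Y. Hashimoto, \emph{On the coupled Ding stability and the Yau-Tian-Donaldson correspondence for Fano manifolds}, arXiv:2412.04028.
\bibitem[FO18]{FO18} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).
\bibitem[HS04]{HS04} M. Haiman and B. Sturmfels, \emph{Multigraded Hilbert schemes}, J. Algebraic Geom. \textbf{13} (2004).
\bibitem[Has23]{Has23} Y. Hashimoto, \emph{Anticanonically balanced metrics and the Hilbert-Mumford criterion for the $\delta_m$-invariant of Fujita-Odaka}, Ann. Global Anal. Geom. \textbf{64} (2023).
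\bibitem[HN19]{HN19} J. Hultgren and D. Witt Nystr\"om, \emph{Coupled K\"ahler-Einstein metrics}, Int. Math. Res. Not. (2019).
\bibitem[Jia20]{Jia20} C. Jiang, \emph{Boundedness of $\Q$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).
\bibitem[JM12]{JM12} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).
\bibitem[Kem78]{Kem78} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).
\bibitem[KM76]{KM76} F. Knudsen and D. Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. \textbf{39} (1976).
\bibitem[Kol90]{Kol90} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. \textbf{32} (1990).
\bibitem[Kol93]{Kol93} J. Koll\'ar, \emph{Effective base point freeness}, Math. Ann. \textbf{296} (1993).
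\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[LWX19]{LWX19} C. Li, X. Wang and C. Xu, \emph{On the proper moduli spaces of smoothable K\"ahler-Einstein Fano varieties}, Duke Math. J. \textbf{168} (2019).
\bibitem[LWX21]{LWX21} C. Li, X. Wang and C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. \textbf{34} (2021).
\bibitem[LX14]{LX14} C. Li and C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014).
\bibitem[LXZ22]{LXZ22} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).
\bibitem[Nak20]{Nak20} S. Nakamura, \emph{Deformation for coupled K\"ahler-Einstein metrics}, arXiv:2003.02410.
\bibitem[RTZ21]{RTZ21} Y. Rubinstein, G. Tian and K. Zhang, \emph{Basis divisors and balanced metrics}, J. Reine Angew. Math. \textbf{778} (2021).
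\bibitem[Tak21]{Tak21} R. Takahashi, \emph{Geometric quantization of coupled K\"ahler-Einstein metrics}, Anal. PDE \textbf{14} (2021).
\bibitem[Wat81]{Wat81} K. Watanabe, \emph{Some remarks concerning Demazure's construction of normal graded rings}, Nagoya Math. J. \textbf{83} (1981).
\bibitem[Xu25]{Xu25} C. Xu, \emph{K-stability of Fano varieties}, New Math. Monogr. 50, Cambridge Univ. Press, 2025.
\bibitem[XZ20]{XZ20} C. Xu and Z. Zhuang, \emph{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. \textbf{192} (2020).
\bibitem[Zha24]{Zha24} K. Zhang, \emph{A quantization proof of the uniform Yau-Tian-Donaldson conjecture}, J. Eur. Math. Soc. \textbf{26} (2024).
\end{thebibliography}
\end{document}
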